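# Map folding is NP-complete

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1997 Edmonds asked for the complexity of deciding whether an $m\times n$ grid of unit squares, with every crease marked mountain or valley, can be folded flat. We prove that this problem is NP-complete, already for $9\times n$ maps. We also show that it is coNP-complete to decide whether a set of creases of a foldable map is a forcing set.

## 1. Introduction

A *map* is a rectangle divided into $m\times n$ unit squares. Every unit segment between two squares is a crease, marked mountain or valley. The *map folding problem* asks whether the map has a flat folded state that obeys the marks. Edmonds posed it in 1997; see [2, 3, 7].

Ballinger et al. [4] list map folding as open, and name global flat-foldability as the chief question left by their work on forcing sets. Eppstein [8] calls the complexity of map folding with more than two rows "a major open problem".

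**Previous results.**

- The problem is solvable in polynomial time for one row [3] and for two rows (Morgan [10]). It is also polynomial when only simple folds are allowed (Arkin et al. [3]).
- A proposed order of the layers can be checked efficiently (Nishat and Whitesides [11]).
- Flat-foldability is NP-hard for general crease patterns (Bern and Hayes [5]), and for subsets of the square grid with diagonals (Akitaya et al. [1]). These reductions use creases in more than two directions.
- Akitaya, Demaine, Hesterberg and Liu [2] proved NP-completeness for a book-embedding generalization, in which the grid is replaced by an arbitrary union of four directed matchings.

No hardness result was known for maps themselves.

**Theorem 1.** *Map folding is NP-complete. It is NP-complete for $m\times n$ maps for every fixed $m\ge 9$.*

Eppstein [8] tests flat-foldability in time factorial in the number of overlapping layers and exponential in a treewidth parameter. That parameter is $1$ for maps. So, unless P = NP, the dependence on the number of layers cannot be made polynomial.

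Following [4], a set $F$ of creases is *forcing* for a foldable assignment $\mu$ if no other foldable assignment agrees with $\mu$ on $F$. For local foldability of the Miura-ori, this can be tested in linear time [4]. For global foldability of maps we obtain the following.

**Theorem 2.** *Given a $9\times n$ map, a folding of it, and a set $F$ of creases, it is coNP-complete to decide whether $F$ is forcing.*

**Idea of the proof.** Two adjacent rows folded together form a flattened tube, a viewpoint used in [10]. A reverse fold pushes later parts of the tube inside an earlier part. Whatever runs through the earlier part must then follow its bends.

We encode binary words as pleated panels. The last row of the map creates a tube around all these panels with $p$ upward bends. The first row creates another with $q$ downward bends. The two kinds of bends may be interleaved in any order, but all panels must meet them in the same order. That order is a common subsequence of the words.

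The seven middle rows keep the panels from slipping out of the tubes, and make both tubes act on the same folded state. As in [2], an order is transmitted by a family of nested edges.

## 2. Preliminaries

### Foldings

We use the standard combinatorial form of the problem [2, 11]. Number rows and columns from $0$, and write $x_i$ for the cell in column $x$ and row $i$. Join adjacent cells by edges.

In a flat folding all cells lie over one square, and each crease lies over one of its four sides. This divides the edges into four matchings, called *pages*:

- A *horizontal edge* between columns $j$ and $j+1$ is on page $E$ if $j$ is even, and on page $W$ if $j$ is odd.
- A *rung* $x_ix_{i+1}$ is on page $N$ if $i$ is even, and on page $S$ if $i$ is odd.

The cells face up and down in a checkerboard pattern. Marking a crease is therefore the same as prescribing which of its two cells is lower. A *folding* is a linear order $<$ on the cells that obeys these prescriptions, and in which no two edges on the same page have alternating ends.

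We place the cells on a vertical axis in this order. An edge *covers* the points strictly between its ends. We use the noncrossing condition constantly, in two forms:

- An edge that covers one end of another edge on its page covers both ends.
- Edges on one page that cover a common point are nested. Their upper ends therefore occur in the reverse order of their lower ends.

The problem is clearly in NP.

### Strands and sheaves

A *strand* with word $w\in\{\uparrow,\downarrow\}^\ell$ is a path $c^0,\dots,c^{2\ell}$ whose edges are alternately on pages $E$ and $W$, beginning with $E$. Its $t$-th *pleat* is the triple $c^{2t-2},c^{2t-1},c^{2t}$. This triple must be increasing if the $t$-th letter of $w$ is $\uparrow$, and decreasing otherwise. Each pleat has one $E$-edge. We call $c^0$ the *west end* and $c^{2\ell}$ the *east end*.

A *sheaf* is a linear order on the cells of some disjoint strands such that:

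- the order obeys their words;
- no two edges on a page cross;
- no $W$-edge covers a west end, and no $E$-edge covers an east end.

Draw a sheaf by putting its cells at integer heights on the vertical axis of the plane. Draw an $E$-edge between heights $s<t$ as the bottom, right and top sides of $[0,t-s]\times[s,t]$. Draw $W$-edges in the same way on the left. Add a horizontal ray going left from each west end, and one going right from each east end.

The strands become disjoint simple curves running from the far left to the far right. Each divides the plane into a part *under* it and a part *over* it. The following facts are immediate.

**(S1)** The curves are linearly ordered from bottom to top. This is also the order of their west ends, and the order of their east ends.

**(S2)** A point of the axis lies over a strand exactly when an odd number of the strand's cells are below it.

### The source problem

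**Lemma 3.** *Given words $w_1,\dots,w_K$ over $\{\uparrow,\downarrow\}$ and positive integers $p,q$ in unary, it is NP-hard to decide whether the words have a common subsequence with exactly $p$ letters $\uparrow$ and $q$ letters $\downarrow$. We may assume that $K\ge3$ is odd and that every word has at least $q$ letters $\downarrow$.*

We call such a subsequence a *solution*. The lemma is a variant of Maier's theorem [9], and the proof follows Blin et al. [6].

*Proof.* Write $0$ for $\downarrow$ and $1$ for $\uparrow$. We reduce from the question whether a graph on $\{1,\dots,q\}$ has an independent set of size $p$. Take the word $(01)^q$ and, for each edge $st$ with $s<t$, the word
$$w_{st}=(01)^{s-1}\,0\,(01)^{t-s}\,0\,(01)^{q-t}.$$
The subsequences of $(01)^q$ with $q$ zeros are the words $z_I$, for $I\subseteq\{1,\dots,q\}$, where $z_I$ keeps the $i$-th one exactly when $i\in I$.

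Deleting zero number $t+1$ from $w_{st}$ shows that $z_I$ is a subsequence of $w_{st}$ if $s\notin I$. Deleting zero number $s$ shows the same if $t\notin I$.

Conversely, an occurrence of $z_I$ in $w_{st}$ omits exactly one zero, say number $e$. If $e\le t$, then $t\notin I$. If $e>t$, then $s\notin I$.

So solutions correspond to independent sets of size $p$. Repeating words makes $K$ odd and at least $3$. ∎

## 3. The map

Fix an instance of Lemma 3, and put
$$\alpha^*=(\downarrow^q\uparrow)^p\downarrow^q,\qquad \beta^*=(\uparrow^p\downarrow)^q\uparrow^p .$$
Every word with $p$ letters $\uparrow$ and $q$ letters $\downarrow$ is a subsequence of both.

### Columns

A *panel* with a word of length $\ell$ is a run of $2\ell+1$ columns. There are $K+2$ panels:

- $X_1,\dots,X_K$, with words $w_1,\dots,w_K$;
- $A$, with word $\uparrow^{|\alpha^*|}$;
- $B$, with word $\downarrow^{|\beta^*|}$.

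Their *intended order* is $A,X_1,\dots,X_K,B$.

A pleat of $A$ is *active* if the corresponding letter of $\alpha^*$ is $\uparrow$. A pleat of $B$ is *active* if the corresponding letter of $\beta^*$ is $\downarrow$. Their other pleats are *idle*. Thus $A$ has $p$ active pleats and $B$ has $q$.

Every column outside the panels is a *hinge* $\mathsf h$ or a *tab* $\mathsf t$. The columns of the map are, in order,
$$\mathsf{t\,h}\;A\;[\mathsf{h\,t\,t\,h}]\;X_K\;[\mathsf{h\,h}]\;X_{K-1}\;[\mathsf{h\,h}]\cdots[\mathsf{h\,h}]\;X_1\;[\mathsf{h\,t\,t\,h}]\;B\;\mathsf{h\,t}.$$
The bracketed groups are *connectors*. Each half of a connector belongs to the panel next to it.

In each row, each panel is a strand. The panels in this list run alternately from west end to east end and from east end to west end. Both $A$ and $B$ run from west to east.

Every west end is joined to a hinge on page $W$, and every east end is joined to a hinge on page $E$. At both ends of $A$ and of $B$, the hinge is followed by a tab.

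### Rows 1 to 7

The rows are numbered $0,\dots,8$. In rows $1$ to $7$ we prescribe the following.

**(O1)** If $x$ is not a hinge, then $x_1<x_2<\dots<x_7$. If $h$ is a hinge, then
$$h_1>h_2>h_3,\qquad h_3<h_4,\qquad h_4>h_5>h_6>h_7 .$$

**(O2)** If a hinge $h$ is adjacent to a non-hinge $x$, then $h_i>x_i$ for $i\le3$ and $h_i<x_i$ for $i\ge4$.

**(O3)** In odd rows, each panel is a strand with its given word. In even rows all its prescriptions are reversed.

**(O4)** Suppose a connector joins $U$ and $V$, with $U$ earlier in the intended order. In odd rows its middle edge is prescribed as follows. If it joins two tabs, the tab of $U$ is lower. If it joins two hinges, the hinge of $U$ is higher. In even rows the prescription is reversed.

### Rows 8 and 0

**(O5)** Call a boundary between two columns *special* if it lies inside an idle pleat of $A$, or in the middle of the connector joining $A$ and $X_K$.

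The horizontal edges of row $8$ are prescribed as in row $7$, except that they are reversed at special boundaries.

In column $0$ the rung from row $7$ to row $8$ goes up, meaning $x_7<x_8$. The direction of this rung changes from each column to the next, except across special boundaries.

Thus row $8$ of $A$ is a strand $A^*$ with word $\alpha^*$. The rungs from $A$ to $A^*$ go up, except in the middle column of each active pleat. The rungs from row $7$ to row $8$ go down at the two hinges of $A$. They go up at its two tabs and at the tab of $X_K$.

**(O6)** Row $0$ is obtained from row $1$ by the same rule. The special boundaries are now those inside idle pleats of $B$, and the middle of the connector joining $X_1$ and $B$. We start from $x_0<x_1$ in the last column.

Thus row $0$ of $B$ is a strand $B^*$ with word $\beta^*$. The description of the rungs in (O5) holds for $B,B^*,X_1$, with up and down exchanged.

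Every crease now has a mark, and the map is constructible in polynomial time. We show that it folds if and only if there is a solution.

## 4. A solution gives a folding

**Lemma 4.** *If there is a solution $z$, then there is a sheaf with strands*
$$A,\ B^*,\ X_1,\dots,X_K,\ A^*,\ B$$
*from bottom to top, with the following property. The rungs between $A$ and $A^*$ have their prescribed directions and do not cross one another. The same holds for the rungs between $B$ and $B^*$.*

*Proof.* Start with one cell per strand, in the stated order. We add pleats at the west ends.

Let $f_1<\dots<f_r$ be the west ends of some consecutive strands. To *prepend $\uparrow$* to these strands, insert new cells
$$c_1<\dots<c_r<d_r<\dots<d_1$$
immediately below $f_1$. Add the $E$-edges $c_jd_j$ and the $W$-edges $d_jf_j$.

The new $E$-edges are nested and cover no old cell. The new $W$-edges are nested, and no old $W$-edge covers any of their ends. They cover none of the resulting west ends. So we again have a sheaf, with the strands in the same order.

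To *prepend $\downarrow$*, do the same upside down, immediately above $f_r$.

Fix an occurrence of $z$ in each of $w_1,\dots,w_K,\alpha^*,\beta^*$. The unused letters of $\alpha^*$ are all $\downarrow$, and those of $\beta^*$ are all $\uparrow$. Read the words from right to left, treating each letter of $z$ simultaneously in all of them:

| Letter | Operation |
|---|---|
| $\uparrow$ of $z$ | Prepend $\uparrow$ jointly to all strands but $B$, and $\downarrow$ to $B$ alone. |
| $\downarrow$ of $z$ | Prepend $\downarrow$ jointly to all strands but $A$, and $\uparrow$ to $A$ alone. |
| unused letter of $w_j$ | Prepend it to $X_j$ alone. |
| unused letter of $\alpha^*$ | Prepend $\downarrow$ to $A^*$ alone, and $\uparrow$ to $A$ alone. |
| unused letter of $\beta^*$ | Prepend $\uparrow$ to $B^*$ alone, and $\downarrow$ to $B$ alone. |

Every strand receives its word. Throughout, the west end of $A$ is the lowest cell and the west end of $B$ is the highest.

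Three of the operations create a pair of rungs between $A$ and $A^*$.

- For a letter $\uparrow$ of $z$, the new rungs are disjoint and cover only new cells. The rung at the new west end goes up and the other goes down, as an active pleat requires.
- For a letter $\downarrow$ of $z$, the new rungs go up, are nested, and cover all old cells.
- For an unused letter of $\alpha^*$, the new rungs go up and are nested immediately around the rung joining the old west ends.

No crossing is created. The argument for $B$ and $B^*$ is symmetric. ∎

Let $\pi$ be the order that this sheaf induces on the panel columns, ignoring $A^*$ and $B^*$. We assemble the folding in three steps.

**Step 1: rows 4 to 7, and row 8 at $A$, its hinges and its tabs.** Form a block $M$ from four consecutive segments, listed from bottom to top:

1. the panel cells of row $4$, in the reverse of $\pi$;
2. those of row $5$, in the order $\pi$;
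3. those of row $6$, in the reverse of $\pi$;
4. those of row $7$ together with $A^*$, in the order of Lemma 4.

The rungs between consecutive segments are nested, and the rungs to $A^*$ stay within the last segment. So $M$ has no crossings.

Let $H_E$ consist of the hinge cells adjacent to the east ends in $M$, in the reverse order of those ends. Let $T_E$ consist of the tab cells adjacent to cells of $H_E$, in the reverse order of those hinge cells. Define $H_W$ and $T_W$ likewise from the west ends. Stack the blocks as
$$H_E<T_E<H_W<T_W<M .$$
This obeys all prescriptions among these cells. There are no crossings, for the following reasons.

- The edges between any two blocks are nested. On page $E$, the family from $H_E$ to $M$ encloses the family from $H_W$ to $T_W$. On page $W$, the family from $H_E$ to $T_E$ lies below the family from $H_W$ to $M$.
- By the sheaf condition, no edge inside $M$ covers an end of an edge leaving $M$ on the same page.
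- The rungs inside each other block form a copy, possibly reversed, of a subset of the rungs of $M$.
- Each edge between two hinges joins consecutive cells.
- The edges between two tabs in one block lie in different row segments. They are not on the page of the edges leaving that block.

**Step 2: rows 1 to 3, and row 0 at $B$, its hinges and its tabs.** Form $M'$ from three segments: row $1$ together with $B^*$ in the order of Lemma 4, then row $2$ in the reverse of $\pi$, then row $3$ in the order $\pi$. Define the other blocks as before, and stack them as
$$M'<T'_W<H'_W<T'_E<H'_E .$$
The same checks apply.

Put all these blocks below those of Step 1. The whole of row $3$ is then ordered oppositely to row $4$, so the rungs between these rows are nested. No other rung on their page covers a cell of row $3$ or $4$. Hence they cross nothing.

**Step 3: the remaining cells.** Put each remaining cell $x_8$ immediately next to $x_7$, on the prescribed side. Its rung covers no cell.

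For two adjacent columns of this kind the prescribed sides are opposite. Their edge in row $8$ thus runs immediately inside or outside their edge in row $7$. It has the right direction and crosses nothing.

The only other new edge joins the east tab of $A$ to the tab of $X_K$ in row $8$. Since $A^*$ directly follows $X_K$ in the sheaf, this edge joins consecutive cells. The tab of $A$ is the higher one, as prescribed.

Complete row $0$ in the same way, using that $B^*$ directly precedes $X_1$. This gives a folding.

## 5. A folding gives a solution

Fix an arbitrary folding of the map.

On rows $1$ to $6$, the pages and the rules (O1)–(O4) are unchanged if we replace row $i$ by row $7-i$ and reverse the order. We call this symmetry *reflection*.

### 5.1 The connectors are rigid

Call two columns *twins* if:

- both are hinges or neither is; and
- their relative order reverses from row $i$ to row $i+1$, for each $i=1,\dots,6$.

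By (O1), the second condition says that their corresponding rungs are nested. Adjacent columns of a panel are twins, and so are the two middle columns of a connector.

**Lemma 5.** *Let $x,y$ be twins. Let $x',y'$ be two further columns, adjacent to $x,y$ respectively, with both adjacencies on the same page. Suppose that one of the two pairs consists of hinges and the other of non-hinges. Then in each of rows $1$ to $7$, the order of $x',y'$ is opposite to that of $x,y$. In particular, $x',y'$ are twins.*

*Proof.* Let $\prec$ mean $>$ if $x,y$ are hinges, and $<$ otherwise. Name the columns so that $x_4\prec y_4$. Since they are twins,
$$x_4\prec y_4\prec y_5\prec x_5\prec x_6\prec y_6\prec y_7\prec x_7 .$$
By (O1) and (O2), $x'_7\prec x'_6\prec x'_5\prec x'_4\prec x_4$, and likewise for $y$.

Consider the eight edges $x'_ix_i$ and $y'_iy_i$ with $4\le i\le7$. All but $x'_4x_4$ cover a point immediately preceding $y_4$. These seven edges are therefore nested, and
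$$x'_7\prec y'_7\prec y'_6\prec x'_6\prec x'_5\prec y'_5\prec y'_4 .$$
This proves the claim in rows $5,6,7$. By reflection it holds in rows $1,2$.

Suppose the claim fails in row $4$. If $y'_5\prec x_4$, then $y'_5y_5$ covers $x_4$ and hence $x'_4$. The rung $x'_5x'_4$ then covers $y'_5$ and hence $y'_4$. This gives $y'_4\prec x'_4$, contrary to our supposition. Therefore
$$x_4\prec y'_5\prec y_4 .$$
The rung $y'_6y'_5$ now covers $x_4$, and hence $x_3$. So
$$y'_6\prec x_3\prec y'_5\prec y_4 .$$
If $x,y$ were hinges, we would have $x_3<y_3<y_4<x_4$. That means $y_4\prec x_3$, a contradiction.

So $x,y$ are not hinges, and $y_3<x_3<x_4<y_4$. The rung $y_3y_4$ covers $y'_5$ and hence $y'_6$. Failure in row $4$ thus implies
$$y_3<y'_6<x_3. \tag{1}$$
Reflection preserves our naming of $x$ and $y$. So failure in row $3$ implies
$$x_4<y'_1<y_4. \tag{2}$$

Continue to suppose failure in row $4$. The edge $y_3y'_3$ does not cover $y_6$, because $y_3<y'_3<y'_4<y_6$. So it does not cover $y'_6$. By (1),
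$$y'_3<y'_6<x_3<x'_3 .$$
Hence the claim also fails in row $3$, and (2) holds.

Now (1) and (2) give $y_1<y'_6<y'_1<y_6$. The edges $y_1y'_1$ and $y'_6y_6$ cross, a contradiction. So the claim holds in row $4$, and by reflection in row $3$. ∎

Apply Lemma 5 outward from the middle of each connector. With (O4), this gives:

> **(T)** The two panel ends joined by a connector are twins. In odd rows they are in the intended order.

### 5.2 The middle rows agree

**Lemma 6.** *For $2\le i\le5$, every panel cell of row $i$ is below every panel cell of row $i+1$. These two rows order the panel columns oppositely.*

*Proof.* List the panel columns in map order. By (T), consecutive columns in the list are twins. Let $I_x$ be the interval from $x_i$ to $x_{i+1}$. Any two such intervals are nested or disjoint, so it suffices to exclude disjointness.

Suppose $I_x$ lies entirely below $I_y$, with $x,y$ as close as possible in the list. They are not consecutive. The interval of each intermediate column meets both $I_x$ and $I_y$, so it contains both.

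Let $u$ be the intermediate column next to $x$, and $v$ the one next to $y$. Possibly $u=v$. Since $x_{i+1}<u_{i+1}$ and $v_i<y_i$, the twin property gives
$$x_{i+2}>u_{i+2}>u_{i+1}>y_i,\qquad y_{i-1}<v_{i-1}<v_i<x_{i+1}.$$
Thus $y_{i-1}<x_{i+1}<y_i<x_{i+2}$. The rungs $y_{i-1}y_i$ and $x_{i+1}x_{i+2}$ are on the same page and cross, a contradiction. ∎

Choose a point $\theta$ separating the panel cells of row $4$ from those of row $5$. By (O1) and (O2), all hinge cells of rows $4$ to $7$ are below $\theta$. By (O5), so are the two hinge cells of $A$ in row $8$.

All panel cells of rows $5$ to $7$ are above $\theta$. So are all cells of $A^*$: the first and last cell of each pleat lie above their neighbours in row $7$, and the middle cell lies between those two.

It follows that *the panels of rows $6$ and $7$, together with $A^*$, form a sheaf*. Indeed, if one of their $W$-edges covered a west end, it would also cover the adjacent hinge cell, which is below $\theta$. The same applies to east ends.

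The same argument upside down, with a point between the panel cells of rows $2$ and $3$, shows that *the panels of rows $1$ and $2$, together with $B^*$, form a sheaf*.

**Lemma 7.** *In rows $1$ and $7$ the panels, viewed as curves, are in the intended order. In rows $2$ and $6$ they are in the reverse order.*

*Proof.* Let $i\in\{6,7\}$. By (T) and (S1), panels joined by a connector are in the asserted order. It remains to show that neither $A$ nor $B$ lies between $X_j$ and $X_{j+1}$, for any $j$.

Suppose one does. Let $u,v$ be the end columns at which $X_j,X_{j+1}$ are connected, and let $u',v'$ be their hinges. Let $y$ be the end column of the offending panel on the same side, with hinge $y'$ and tab $y''$.

Let $Z$ be the open interval between $u'_i$ and $v'_i$, and let $Z'$ be the open interval between $u_i$ and $v_i$. Then $Z<\theta<Z'$, and $y_i\in Z'$ by (S1).

The edges $u'_iu_i$ and $v'_iv_i$ are nested on some page $P$. The edge $u'_iv'_i$ is on the other horizontal page $Q$. Hence:

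- a $P$-edge with one end in $Z\cup Z'$ has both ends there;
- a $Q$-edge with one end in $Z$ has both ends there.

As $y'_i<\theta$, we get $y'_i\in Z$, and then $y''_i\in Z$. Since
$$y'_i<y'_5<y'_4<y''_4<y''_i,$$
both $y'_5$ and $y'_4$ lie in $Z$.

*Case $i=7$.* We obtain $y_5\in Z\cup Z'$. But $y_5$ is above $\theta$, and it is below $Z'$ by Lemma 6. This is a contradiction.

*Case $i=6$.* Every cell of row $3$ is below $\theta$. For panel columns and hinges this follows from $x_3<x_4<\theta$. For tabs it then follows from (O2).

The interval $Z'$ is covered by the outer one of the nested rungs $u_5u_6$ and $v_5v_6$, and that rung lies above $\theta$. If $Z'$ contained a cell $x_4$, the rung would also cover $x_3$, which is impossible. So row $4$ avoids $Z'$.

Walking along row $4$ from $y'_4$, we therefore never leave $Z$. But $u'_4\notin Z$: as $u',v'$ are twins, $u'_4$ is above both $u'_6$ and $v'_6$. This is a contradiction.

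The reflection of the case $i=6$ proves the claim for row $1$. Finally, rows $2$ and $6$ order the panel columns identically by Lemma 6. ∎

**Lemma 8.** *Rows $1$ and $7$ induce the same order on the panel columns.*

*Proof.* Let $A_6,A_7$ be the strands of $A$ in rows $6,7$. By (O1) and (S1), $A_7$ lies over $A_6$. By Lemma 7, all other panels of row $6$ lie under $A_6$, and all panels of row $7$ lie over it.

Let $x$ be a panel column outside $A$. By (S2), the rung $x_6x_7$ covers a cell of $A_6$. It therefore covers that cell's entire rung to row $7$.

Since $A_7$ is increasing and $A_6$ is decreasing, every rung between them contains the rung joining their west ends. Thus all panel rungs between rows $6$ and $7$ cover a common point, and these rows order the panel columns oppositely.

The same argument upside down, with $B$ in place of $A$, applies to rows $2$ and $1$. Together with Lemma 6, this gives six reversals from row $1$ to row $7$. ∎

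Let $\pi$ be this common order. We regard it as a sheaf with strands $A,X_1,\dots,X_K,B$, from bottom to top.

### 5.3 Reading off the subsequence

**Lemma 9.** *In $\pi$, the $E$-edge of each active pleat of $A$ covers a point lying over $X_K$. The $E$-edge of each active pleat of $B$ covers a point lying under $X_1$.*

*Proof.* Let $y,v$ be the east end columns of $A,X_K$, with hinges $y',v'$ and tabs $y'',v''$. The prescriptions and Lemma 5 give
$$y'_8<y'_7<y''_7<v''_7<v''_8<y''_8,\qquad v'_7<y'_7<y_7<y_8 .$$
The edge $y'_8y''_8$ covers $v''_7$, hence $v'_7$. So $y'_8<v'_7<y_8$. The edge $y'_8y_8$ therefore covers $v'_7$, hence $v_7$.

Thus $v_7<y_8$. By (S1), $A^*$ lies over the strand $X_K$ of row $7$.

Let $c,d$ be the first two columns of an active pleat of $A$. By (O5),
$$c_7<c_8<d_8<d_7 .$$
So the edge $c_7d_7$ covers the point $c_8$, which lies over $X_K$. By (S2), this remains true when we keep only the strands of row $7$.

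The same argument upside down, at the west ends of $B$ and $X_1$, shows that $B^*$ lies under the strand $X_1$ of row $1$. The first two columns $c,d$ of an active pleat of $B$ satisfy $c_1>c_0>d_0>d_1$. This proves the second claim in row $1$, and hence in $\pi$. ∎

**Lemma 10.** *There is a solution.*

*Proof.* Draw $\pi$ as in Section 2. For each of the $p+q$ active pleats, choose a point given by Lemma 9. Perturb these points so that their heights are distinct and are not integers. Join each point by a horizontal segment to the vertical side of its pleat's $E$-edge. These segments are pairwise disjoint.

Direct the segments of $A$ leftward, from $A$ to the axis. Direct the segments of $B$ rightward, from the axis to $B$. Every segment then starts under $X_1$ and ends over $X_K$.

Let $\Omega$ be the infinite strip bounded by a curve running just under $X_1$ and a curve running just over $X_K$. Each segment contains a subsegment that crosses $\Omega$ from its lower boundary to its upper boundary. Choose one such crosscut for each segment.

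Each crosscut separates the west end of $\Omega$ from its east end, and has the western part on its left. As the crosscuts are disjoint, they are linearly ordered from west to east. Read them in this order, writing $\uparrow$ for a crosscut of $A$ and $\downarrow$ for a crosscut of $B$. This gives a word $z$ with $p$ letters $\uparrow$ and $q$ letters $\downarrow$.

Now follow any $X_j$ from west to east. It stays in $\Omega$, so it meets every crosscut, and its first meetings with them occur in the order just described. Each first meeting is on the vertical side of an $E$-edge, and is made from the left side of the crosscut.

A crosscut of $A$ points left, so $X_j$ is travelling upward there. The edge thus belongs to a pleat with letter $\uparrow$. A crosscut of $B$ points right, so the edge belongs to a pleat with letter $\downarrow$.

These pleats of $X_j$ are distinct. An edge met by a segment of $A$ is nested inside the corresponding $E$-edge of $A$, and the $E$-edges of the increasing strand $A$ cover disjoint intervals. The same holds for the decreasing strand $B$.

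Hence $z$ is a subsequence of $w_j$ for every $j$. ∎

## 6. Proofs of the theorems

**Proof of Theorem 1.** By Sections 4 and 5, the map of Section 3 folds exactly when there is a solution. Lemma 3 gives NP-hardness for nine rows, and the problem is in NP.

To add a row, copy the horizontal prescriptions of the last row and give the new rungs alternating directions. Any folding extends to the new row as in Step 3 of Section 4. Conversely, a folding of the larger map restricts to the smaller one. This proves the theorem for every fixed $m\ge9$. ∎

**Proof of Theorem 2.** A second assignment agreeing on $F$, together with a folding of it, certifies that $F$ is not forcing. So the problem is in coNP.

Let $\mu'$ be the assignment of Section 3. Let $C$ consist of the following edges:

- the rungs $x_7x_8$, from column $0$ through the east tab of $A$;
- the edge of row $8$ joining that tab to the tab of $X_K$.

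Obtain $\mu$ from $\mu'$ by reversing all prescriptions in $C$. Let $F$ be the complement of $C$.

By Maekawa's theorem, a foldable assignment has one or three mountains at every interior vertex of the grid. So two foldable assignments differ on an even number of creases at each such vertex. Consecutive creases of $C$ share an interior vertex that meets no other crease of $C$.

Consequently, if $\mu$ is foldable, the only other assignment that can be foldable and agree with it on $F$ is $\mu'$. Then $F$ is forcing exactly when there is no solution. It remains to construct a folding of $\mu$ in polynomial time.

Every $w_j$ contains $\downarrow^q$ as a subsequence. Run the construction of Lemma 4 with $z=\downarrow^q$, omitting $A$ and $A^*$. This gives a sheaf $B^*,X_1,\dots,X_K,B$ with valid rungs between $B$ and $B^*$.

Build a second sheaf with $A^*$ under $A$. For an active pleat, prepend $\uparrow$ jointly to both strands. For an idle pleat, prepend $\uparrow$ to $A$ alone and $\downarrow$ to $A^*$ alone.

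In the first case the new rungs are disjoint and cover only new cells. In the second they are nested immediately inside the rung joining the old west ends. So the rungs do not cross, and their directions are those of $\mu$.

Place this sheaf entirely below the first, and carry out Steps 1–3 of Section 4. The only change is that the edge of $C$ in row $8$ now runs immediately outside the corresponding edge of row $7$. It has the same direction as that edge, as $\mu$ requires. This is a folding of $\mu$. ∎

The complexity of map folding remains open for $3\le m\le8$. Our argument also does not settle global flat-foldability for the Miura-ori, whose oblique creases impose additional constraints.
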